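\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cthm}{Classical Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exa}[equation]{Example}

\newcommand{\kk}{\Bbbk}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\AQ}{\mathrm{D}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\amp}{\operatorname{amp}}
\newcommand{\RHom}{\mathrm{R}\!\operatorname{Hom}}
\newcommand{\lot}{\otimes^{\mathrm{L}}}

\begin{document}

\title[The amplitude of the cotangent complex]{The amplitude of the cotangent complex and the conjectures of Herzog and Vigu\'e-Poirrier}
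\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish a new inequality for Poincar\'e series over commutative DG-rings.
It implies that, in characteristic zero, the cotangent complex of a local DG-ring with bounded cohomology over a regular base is either perfect or of infinite amplitude.
For rings, this proves Herzog's conjecture in characteristic zero: bounded cotangent homology forces a complete intersection.
For all other local rings we show that cotangent homology and cohomology grow exponentially, with coefficients in any nonzero finitely generated module.
The argument also applies to non-negative DG-rings.
There it proves the conjecture of Vigu\'e-Poirrier that the homology of the free loop space of a rationally hyperbolic finite complex grows exponentially.
Hence a generic metric on a rationally hyperbolic manifold has exponentially many closed geodesics.
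\end{abstract}

\setcounter{tocdepth}{1}
\setcounter{section}{-1}
\maketitle
\tableofcontents

\section{Introduction}

Two DG-modules govern the singularities of a commutative DG-ring: the dualizing DG-module and the cotangent complex.
Shaul \cite{Sh} determined what is measured by the amplitude
\[
\amp(M)=\sup\{i\mid \HH^i(M)\neq 0\}-\inf\{i\mid \HH^i(M)\neq 0\}
\]
of the first one. Over a noetherian local DG-ring $A$ with bounded cohomology it is at least $\amp(A)$, and equality means that $A$ is local-Cohen-Macaulay.
He also proposed carrying such results over to the non-negative DG-rings of topology. For later amplitude inequalities see \cite{FN}.

In this paper we determine when the cotangent complex has finite amplitude, both in algebra and in topology.
In each subject this question leads to a conjecture from the early 1980s.
The background consists of two parallel theorems.
For a local ring $R$ with residue field $\kk$, let $\rho_R$ be the radius of convergence of $\sum_i\dim_\kk\operatorname{Tor}^R_i(\kk,\kk)t^i$.

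\begin{cthm}[{\cite{AH}, \cite[Section 8]{Av}}]\label{cA}
Let $Q$ be a regular local ring containing $\QQ$, and let $R=Q/I$. The following are equivalent:
\begin{enumerate}
\item The ring $R$ is a complete intersection.
\item The cotangent complex $\LL_{R/Q}$ is perfect.
\item One has $\rho_R\ge 1$.
\end{enumerate}
\end{cthm}

For a space $X$, write $b_i(X)=\dim_\QQ\HH^i(X;\QQ)$. Let $\rho_X$ be the radius of convergence of $\sum_i b_i(\Omega X)t^i$, where $\Omega X$ is the based loop space.

\begin{cthm}[{\cite{FHT82}, \cite[Section 33]{FHT}}]\label{cB}
Let $X$ be a simply connected space with finite dimensional rational cohomology.
Then $\pi_*(X)\otimes\QQ$ is infinite dimensional if and only if $\rho_X<1$.
\end{cthm}

A space $X$ as above with $\rho_X<1$ is called \textbf{rationally hyperbolic}.
Both theorems count the generators of a cotangent complex. The two conjectures concern its homology, where it is far from clear that anything survives.
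We write $\AQ_n(R/Q;N)$ and $\AQ^n(R/Q;N)$ for Andr\'e-Quillen homology and cohomology.

Herzog \cite{He} conjectured that $R$ is a complete intersection as soon as $\AQ_n(R/Q;R)=0$ for $n\gg0$, that is, as soon as $\amp(\LL_{R/Q})<\infty$.
He proved this for rings of characteristic zero over which all finitely generated modules have rational Poincar\'e series.
The theorems of Avramov \cite{Av99} and of Briggs and Iyengar \cite{BI} reach the same conclusion, but from vanishing with all coefficients.

Vigu\'e-Poirrier \cite{Vi}, following Gromov's work \cite{Gr} on closed geodesics, conjectured that the Betti numbers of the free loop space $\mathcal{L}X$ grow exponentially whenever $X$ is a rationally hyperbolic finite complex.
She proved it for wedges of spheres. It has since been established for classes of connected sums and coformal spaces by Lambrechts \cite{La1,La2}, and under various structural hypotheses in \cite{FHT13,HT}.
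To our knowledge both conjectures have remained open in general.

Our first result is a derived form of Herzog's conjecture, with arbitrary coefficients.

\begin{thm}\label{thm:dg}
Let $Q$ be a regular local ring containing $\QQ$.
Let $A$ be a non-positive noetherian local DG-ring over $Q$ with bounded cohomology, such that $Q\to\HH^0(A)$ is surjective.
For $0\ncong N\in\D^{\mathrm b}_{\mathrm f}(A)$ the following are equivalent:
\begin{enumerate}
\item The DG-module $\LL_{A/Q}$ is perfect.
\item One has $\amp(\LL_{A/Q}\lot_A N)<\infty$.
\item One has $\amp(\RHom_A(\LL_{A/Q},N))<\infty$.
\end{enumerate}
\end{thm}

For rings we obtain a quantitative statement.
We measure a finitely generated $Q$-module $M$ by its total Betti number $\beta(M)=\sum_i\dim_\kk\operatorname{Tor}_i^Q(\kk,M)$, which is at most $2^{\dim Q}$ times its length.

\begin{thm}\label{thm:herzog}
Let $(Q,\mathfrak n)$ be a regular local ring containing $\QQ$, and let $R=Q/I$ with $I\subseteq\mathfrak n^2$.
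Suppose that $R$ is not a complete intersection.
\begin{enumerate}
\item For every finitely generated $R$-module $N\neq0$,
\[
\limsup_{n\to\infty}\beta(\AQ_n(R/Q;N))^{1/n}\ \ge\ \rho_R^{-1}\ >\ 1,
\]
and the same holds for $\AQ^n(R/Q;N)$.
\item There are $c,\lambda,\theta>0$ such that for every large $n$, some $i\in[n,\lambda n]$ satisfies
$\beta(\AQ_i(R/Q;R))\ge c\, i^{-\theta-1}\rho_R^{-i}$.
\end{enumerate}
\end{thm}

The completion of any noetherian local $\QQ$-algebra has such a presentation.
The base may also be singular. The next result strengthens the solution by Avramov and Halperin \cite{AH} of Quillen's conjecture for maps of finite flat dimension in characteristic zero.

\begin{thm}\label{thm:relative}
Let $Q\to R$ be a map of noetherian $\QQ$-algebras which is essentially of finite type and locally of finite flat dimension.
If $\amp(\LL_{R/Q})<\infty$, then $Q\to R$ is a locally complete intersection map.
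\end{thm}

On the topological side we prove the conjecture of Vigu\'e-Poirrier, and identify the rate of growth.

\begin{thm}\label{thm:loop}
Let $X$ be a rationally hyperbolic space.
There are $c,\lambda,\theta>0$ such that for every large $n$, some $i\in[n,\lambda n]$ satisfies
\[
b_i(\mathcal LX)\ge c\, i^{-\theta-1}\rho_X^{-i}.
\]
In particular, there is $\gamma>1$ with $\sum_{i\le n}b_i(\mathcal LX)\ge\gamma^n$ for all large $n$, and
\[
\limsup_{n\to\infty} b_n(\mathcal LX)^{1/n}=\limsup_{n\to\infty} b_n(\Omega X)^{1/n}.
\]
\end{thm}

Consequences for closed geodesics and for spaces of maps are given in Corollaries \ref{cor:geo} and \ref{cor:map}.

The strategy starts from an observation which underlies \cite{He} and \cite{La2}: the Poincar\'e series of the cotangent complex is essentially the logarithm of that of the residue field, and a logarithm is not a rational function.
Poincar\'e series can be irrational \cite{An1}, so this alone does not suffice.
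We replace rationality by a weaker property which always holds.
If a DG-module has small homology, then along the real axis its Poincar\'e series blows up to an \emph{integer} order (Theorem \ref{thm:order}).
This still excludes a logarithm.

The paper is organized as follows.
Section \ref{sec:prel} sets up notation that treats both gradings at once.
In Section \ref{sec:splice} we cut several copies of the resolution of the residue field, splice their tensor products, and obtain the basic inequality.
Section \ref{sec:order} deduces the integrality theorem, and Section \ref{sec:cot} applies it to the cotangent complex.
Theorems \ref{thm:dg}, \ref{thm:herzog} and \ref{thm:relative} are proved in Section \ref{sec:alg}, and Theorem \ref{thm:loop} in Section \ref{sec:top}.

\numberwithin{equation}{section}

\section{Preliminaries}\label{sec:prel}

Throughout, $\kk$ is a field of characteristic zero, and \textbf{all DG-rings are commutative}, with a differential of degree $+1$.
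For minimal resolutions and minimal models we refer to \cite{Av} in the non-positive case and to \cite{FHT} in the non-negative case.
We write $f\asymp g$ if $f/g$ lies between two positive constants in the range under discussion.

\subsection{Connected DG-rings}

Fix a sign $\sigma$, equal to $-1$ in the non-positive case and to $+1$ in the non-negative case.
For a DG-module $M$ set
\[
M_i=M^{\sigma i},\qquad h_i(M)=\dim_\kk\HH^{\sigma i}(M).
\]
In Sections \ref{sec:prel} to \ref{sec:cot}, \textbf{the word degree refers to the lower index}.
So the differential maps $M_i$ to $M_{i+\sigma}$, and $h_i(M[1])=h_{i+\sigma}(M)$.

\begin{dfn}
A DG-ring $A$ over $\kk$ is \textbf{connected} if $A=\bigoplus_{i\ge0}A_i$ with $A_0=\kk$ and $\dim_\kk A_i<\infty$,
the ideal $\m=\bigoplus_{i>0}A_i$ is stable under the differential, and $A_1=0$ in case $\sigma=+1$.
It is \textbf{finite} if moreover $\dim_\kk A<\infty$.
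\end{dfn}

Finite DG-rings are zero-dimensional local-Cohen-Macaulay DG-rings in the sense of \cite[Theorem 2(b) and Section 9]{Sh}.
All our theorems will be reduced to this case.

Let $A$ be connected. Denote by $\D_{\ge0}(A)$ the class of DG-modules $M$ such that $h_i(M)$ is finite for all $i$ and zero for $i<0$. For such $M$ put
\[
H_M(t)=\sum_i h_i(M)t^i,\qquad P_M(t)=\sum_i h_i(\kk\lot_AM)t^i .
\]
We write $U(t)=P_\kk(t)=\sum_i u_it^i$, and let $\rho$ be its radius of convergence.

\subsection{Minimal resolutions and their truncations}

We call a DG-module $F$ \textbf{minimal} if $dF\subseteq\m F$, and $F$ is free as a graded module on a basis in degrees $i\ge0$, with a finite number $f_i$ of elements of degree $i$.
Every $M\in\D_{\ge0}(A)$ has a minimal resolution $F$, and then $P_M(t)=\sum_i f_it^i$.
Tensor products of minimal DG-modules are minimal, so
\begin{equation}\label{eq:mult}
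P_{M\lot_AN}=P_M\,P_N .
\end{equation}

The differential of a basis element involves only basis elements of smaller degree.
Hence $F$ is semi-free, and for $n\in\ZZ$ the basis elements of degree $<n$ span a DG-submodule $F_{<n}$.
We put $F_{\ge n}=F/F_{<n}$.
Filtering by the $F_{<n}$ gives, for any DG-module $N$,
\begin{equation}\label{eq:filt}
h_s(F\otimes_AN)\le\sum_i f_i\,h_{s-i}(N).
\end{equation}

\begin{lem}\label{lem:trunc}
Let $A$ be finite, with $A_i=0$ for $i>D$, and let $F$ be minimal.
Then $h_i(F_{\ge n})=0$ for $i<n$, and $h_n(F_{\ge n})=f_n$. Moreover
\[
h_i(F_{\ge n})\le h_i(F)+
\begin{cases}
\dim_\kk(A)\cdot(f_{n-D-1}+\dots+f_{n-1}), & \text{if } n\le i\le n+D,\\
0, & \text{if } i>n+D.
\end{cases}
\]
\end{lem}
\begin{proof}
The first two claims are immediate from minimality.
The long exact sequence gives $h_i(F_{\ge n})\le h_i(F)+\dim_\kk (F_{<n})_{i+\sigma}$.
Only basis elements with degree in $[i-1-D,n-1]$ contribute to the last term.
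\end{proof}

The next fact is well known; compare \cite{An2}.

\begin{lem}\label{lem:diverge}
If $A$ is finite then $\rho>0$. If also $\rho<\infty$, then $U(t)\to\infty$ as $t\uparrow\rho$.
\end{lem}
\begin{proof}
Let $T$ be the minimal resolution of $\kk$, and let $n\ge1$.
Lemma \ref{lem:trunc} gives $u_n\le\dim_\kk(A)(u_{n-D-1}+\dots+u_{n-1})$, so $\rho>0$.
Suppose that $\rho$ and $U(\rho)$ are finite, and put $s_n=\sum_{i\ge n}u_i\rho^i$.
By (\ref{eq:filt}) and Lemma \ref{lem:trunc},
\[
s_n=P_{T_{\ge n}}(\rho)\le U(\rho)H_{T_{\ge n}}(\rho)\le C(s_{n-D-1}-s_n),
\]
with $C$ independent of $n$.
So $s_n$ decays geometrically, contrary to the definition of $\rho$.
\end{proof}

\subsection{Minimal models and the cotangent complex}\label{sec:models}

A connected DG-ring $A$ has a minimal model $\Lambda V\to A$.
This is a quasi-isomorphism from a connected DG-ring which is free graded-commutative on $V$ and has $dV\subseteq\Lambda^{\ge2}V$.
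If $A$ has finite dimensional cohomology, then the quotient of $\Lambda V$ by a suitable acyclic ideal is finite.
Quasi-isomorphisms of DG-rings induce equivalences of derived categories that preserve all invariants used here, so in this case we may replace $A$ by a finite DG-ring.

The cotangent complex of $A$ is the minimal DG-module
\[
\LL_A=A\otimes_{\Lambda V}\Omega^1_{\Lambda V/\kk},
\]
which is free on a copy of $V$. It is perfect exactly when $\dim_\kk V<\infty$.
Put $\varepsilon_i=\dim_\kk V_{i+\sigma}$.
Since $\operatorname{Tor}^{\Lambda V}(\kk,\kk)\cong\Lambda(V[1])$, we have
\begin{equation}\label{eq:product}
U(t)=\frac{\prod_{i\text{ odd}}(1+t^i)^{\varepsilon_i}}{\prod_{i\text{ even}}(1-t^i)^{\varepsilon_i}},
\qquad
P_{\LL_A}(t)=t^\sigma\sum_{i\ge1}\varepsilon_it^i .
\end{equation}

\section{Splicing resolutions over commutative DG-rings}\label{sec:splice}

In this section $A$ is connected, but not necessarily finite.
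We let $T$ be the minimal resolution of $\kk$, and write $\otimes$ for $\otimes_A$.

For $n\in\ZZ$, the off-diagonal block of the differential of $T$ is a map of DG-modules
\[
\partial_n:T_{\ge n}\to T_{<n}[1].
\]
Its image lies in $\m T_{<n}[1]$, and its homotopy fiber is $T\simeq\kk$.
For $n\le0$ it is the map $T\to0$.
Given $j\ge0$ and $\bn=(n_0,\dots,n_j)\in\ZZ^{j+1}$, put
\[
|\bn|=\sum_i n_i,\qquad T_{\ge\bn}=\bigotimes_i T_{\ge n_i},\qquad T_{<\bn}=\bigotimes_i T_{<n_i}.
\]

\begin{dfn}
The \textbf{splice} $Y(\bn)$ is the homotopy fiber of
\[
\partial_\bn=\partial_{n_0}\otimes\dots\otimes\partial_{n_j}:T_{\ge\bn}\to T_{<\bn}[j+1].
\]
\end{dfn}

Tensor products of truncated resolutions were used in a related spirit by Benson and Carlson \cite{BC} in group cohomology.

\begin{lem}\label{lem:triangles}
There is a distinguished triangle
\begin{equation}\label{eq:tri1}
T_{<\bn}[j]\to Y(\bn)\to T_{\ge\bn}\to T_{<\bn}[j+1].
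\end{equation}
If $j\ge1$ and $\bn'=(n_0,\dots,n_{j-1})$, there is also a distinguished triangle
\begin{equation}\label{eq:tri2}
Y(\bn')\otimes T_{<n_j}\to T_{\ge\bn'}\otimes T\to Y(\bn)\to Y(\bn')\otimes T_{<n_j}[1].
\end{equation}
\end{lem}
\begin{proof}
The first triangle is the definition.
Up to sign, $\partial_\bn$ is the composition
\[
T_{\ge\bn'}\otimes T_{\ge n_j}\xrightarrow{1\otimes\partial_{n_j}}
T_{\ge\bn'}\otimes T_{<n_j}[1]\xrightarrow{\partial_{\bn'}\otimes1}
T_{<\bn'}[j]\otimes T_{<n_j}[1].
\]
The homotopy fibers of these two maps are $T_{\ge\bn'}\otimes T$ and $Y(\bn')\otimes T_{<n_j}[1]$.
Now apply the octahedral axiom.
\end{proof}

After tensoring with a DG-module $M$, the second triangle computes the homology of the splice in terms of $P_M$, up to an error.
The first bounds it in terms of $H_M$. We compare the two after averaging over $\bn$.

Fix $0<\tau\le1$ and $M\in\D_{\ge0}(A)$ such that $U$ and $P_M$ converge on $(0,\tau)$. Define
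\[
\delta_M(x)=\frac{P_M(\tau e^{-x})}{U(\tau e^{-x})}\qquad(0<x\le1).
\]
The symbol $\bx$ will always denote a sequence $0<x_0<\dots<x_j\le1$.
We put $t_i=\tau e^{-x_i}$ and $\bt^\bn=t_0^{n_0}\cdots t_j^{n_j}$.
For any function $\delta:(0,1]\to[0,\infty)$, let
\[
\Delta_i(\delta;\bx)=\frac{\delta(x_i)}{\prod_{l\neq i}|x_i-x_l|}\qquad(0\le i\le j).
\]
These are the absolute values of the terms of the $j$-th divided difference of $\delta$.
Finally, for $a\in\ZZ$ set
\[
\mu_j(a;\bx)=\frac{1}{U(t_0)\cdots U(t_j)}\sum_{\bn\in\ZZ^{j+1}}h_{|\bn|+a}\bigl(Y(\bn)\otimes M\bigr)\,\bt^\bn,
\]
and let $\mu_j^{\le\ell}(a;\bx)$ be the part of this sum with $|\bn|\le\ell$.
All sums below have non-negative terms, so they may be rearranged freely.

\begin{prop}\label{prop:key}
There is a constant $C$, depending only on $j$ and $\tau$, such that for all $\bx$:
\begin{enumerate}
\item For every $a\in\ZZ$,
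\[
\mu_j(a;\bx)\le C\sum_{i=0}^j t_i^{-a}\Delta_i(\delta_M;\bx).
\]
\item One has
\[
\Delta_j(\delta_M;\bx)\le C\Bigl(\mu_j(-1;\bx)+\sum_{i<j}\Delta_i(\delta_M;\bx)\Bigr).
\]
\item For every $\ell\ge0$,
\[
\mu_j^{\le\ell}(-1;\bx)\le C\sum_{0\le r\le\ell+j}(r+1)^jh_r(M)\tau^r .
\]
\end{enumerate}
\end{prop}
\begin{proof}
Write $P_M(t)=\sum_r w_rt^r$ and $\Delta_i=\Delta_i(\delta_M;\bx)$. Note that $\tau/e\le t_i\le1$.

We prove (1) and (2) by induction on $j$.
For $j=0$ we have $Y(n_0)\simeq T$, so $\mu_0(a;x_0)=t_0^{-a}\delta_M(x_0)$ and both claims hold.

Let $j\ge1$. Define $G(a)$ and $E(a)$ by the formula for $\mu_j(a;\bx)$, with $Y(\bn)$ replaced by $T_{\ge\bn'}\otimes T$ and by $Y(\bn')\otimes T_{<n_j}$, respectively.
The triangle (\ref{eq:tri2}) gives
\begin{equation}\label{eq:GE}
\mu_j(a;\bx)\le G(a)+E(a+\sigma),\qquad G(a)\le\mu_j(a;\bx)+E(a).
\end{equation}

We first compute $G(a)$. Since $T\simeq\kk$ and $T_{\ge\bn'}$ is minimal,
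\[
h_{|\bn|+a}(T_{\ge\bn'}\otimes T\otimes M)=\sum u_{m_0}\cdots u_{m_{j-1}}w_r,
\]
where the sum runs over $m_i\ge\max(n_i,0)$ and $r\ge0$ with $r+\sum_{i<j}m_i=|\bn|+a$.
Put $g_i=m_i-n_i$ for $i<j$. Then $n_j=r+\sum_{i<j}g_i-a$, so that
\[
\bt^\bn=t_j^{r-a}\prod_{i<j}t_i^{m_i}(t_j/t_i)^{g_i}.
\]
As $\bn$ varies, $m_i$, $g_i$ and $r$ run independently over the non-negative integers. Hence
\[
G(a)=t_j^{-a}\,\delta_M(x_j)\prod_{i<j}\bigl(1-e^{-(x_j-x_i)}\bigr)^{-1}.
\]
Since $y/2\le1-e^{-y}\le y$ for $0<y\le1$, we get
\begin{equation}\label{eq:G}
t_j^{-a}\Delta_j\le G(a)\le2^jt_j^{-a}\Delta_j .
\end{equation}

Next we bound $E(a)$. By (\ref{eq:filt}),
\[
h_{|\bn|+a}\bigl(Y(\bn')\otimes T_{<n_j}\otimes M\bigr)\le\sum_{0\le m<n_j}u_m\,h_{|\bn'|+a+n_j-m}\bigl(Y(\bn')\otimes M\bigr).
\]
Put $g=n_j-m$ and $\bx'=(x_0,\dots,x_{j-1})$. Summing over $m$ cancels the factor $U(t_j)$.
With $C'$ the constant for $j-1$, the induction hypothesis yields
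\[
E(a)\le\sum_{g\ge1}t_j^g\,\mu_{j-1}(a+g;\bx')
\le C'\sum_{i<j}t_i^{-a}\Delta_i(\delta_M;\bx')\sum_{g\ge1}e^{-g(x_j-x_i)}.
\]
The inner sum is at most $(x_j-x_i)^{-1}$, so
\begin{equation}\label{eq:E}
E(a)\le C'\sum_{i<j}t_i^{-a}\Delta_i .
\end{equation}
Substituting (\ref{eq:G}) and (\ref{eq:E}) into (\ref{eq:GE}) proves (1), and with $a=-1$ it proves (2).

For (3), observe that $T_{\ge\bn}\otimes M$ has no homology in degrees $<|\bn|$.
So (\ref{eq:tri1}) and (\ref{eq:filt}) give
\[
h_{|\bn|-1}(Y(\bn)\otimes M)\le h_{|\bn|-1+\sigma j}(T_{<\bn}\otimes M)\le\sum_{0\le m_i<n_i}u_{m_0}\cdots u_{m_j}\,h_r(M),
\]
where $g_i=n_i-m_i\ge1$ and $r=g_0+\dots+g_j-1+\sigma j$.
If $|\bn|\le\ell$ then $r\le\ell+j$.
For a given $r\ge0$ there are at most $\binom{r+j}{j}\le(r+1)^j$ choices of $(g_0,\dots,g_j)$, and each satisfies $\prod_i t_i^{g_i}\le\tau^{r-j}$.
Multiply by $\bt^\bn$ and sum. The sum over the $m_i$ contributes at most $U(t_0)\cdots U(t_j)$, and (3) follows.
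\end{proof}

Combining (2) and (3), and letting $\ell\to\infty$, we obtain the basic inequality.

\begin{cor}\label{cor:upper}
With a constant $C$ depending only on $j$ and $\tau$, for all $\bx$,
\[
\Delta_j(\delta_M;\bx)\le C\Bigl(\sum_{r\ge0}(r+1)^jh_r(M)\tau^r+\sum_{i<j}\Delta_i(\delta_M;\bx)\Bigr).
\]
\end{cor}

We also need a bound in the opposite direction.

\begin{cor}\label{cor:lower}
Let $A\to B$ be a map of connected DG-rings, where $B$ is finite and $\m_B^{j+1}=0$.
With a constant $c>0$ depending only on $j$ and $\tau$, for all $\bx$,
\[
\sum_{i=0}^j\Delta_i(\delta_B;\bx)\ge c .
\]
\end{cor}
\begin{proof}
Take $M=B$; the series $P_B$ converges on $(0,\tau)$ by (\ref{eq:filt}).
The map $\partial_\bn$ has entries in $\m^{j+1}$, so $\partial_\bn\otimes B=0$.
Thus $T_{\ge\bn}\otimes B$ is a direct summand of $Y(\bn)\otimes B$.
If all $n_i\ge0$, it is a minimal DG-module over $B$ with $u_{n_0}\cdots u_{n_j}$ basis elements of degree $|\bn|$ and none of smaller degree.
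Hence $h_{|\bn|}(Y(\bn)\otimes B)\ge u_{n_0}\cdots u_{n_j}$, and so $\mu_j(0;\bx)\ge1$.
Apply Proposition \ref{prop:key}(1) with $a=0$.
\end{proof}

\section{Singularities of Poincar\'e series over finite DG-rings}\label{sec:order}

The two inequalities above force a function to vanish to an integer order, for the following elementary reason. Lower limits are taken as $x\downarrow0$.

\begin{lem}\label{lem:calculus}
Let $\delta:(0,1]\to[0,\infty)$ be a function, and let $j\ge0$.
\begin{enumerate}
\item If $\sum_{i\le j}\Delta_i(\delta;\bx)\ge c>0$ for all $\bx$, then $\liminf\delta(x)/x^j>0$.
\item Suppose that $\liminf\delta(x)/x^i=0$ for $0\le i<j$, and that for all $\bx$,
\[
\Delta_j(\delta;\bx)\le C\Bigl(1+\sum_{i<j}\Delta_i(\delta;\bx)\Bigr).
\]
Then $\delta(x)\le Cx^j$ for all $x$.
\end{enumerate}
\end{lem}
\begin{proof}
If $x_l\le x_{l+1}/2$ for all $l<j$, then
\[
\Delta_i(\delta;\bx)\le\frac{2^j}{x_{i+1}\cdots x_j}\cdot\frac{\delta(x_i)}{x_i^i}.
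\]
In case (2), fix $x_j$ and choose $x_{j-1},\dots,x_0$ in this order, so that $\sum_{i<j}\Delta_i(\delta;\bx)$ is as small as we like.
Since $\Delta_j(\delta;\bx)\ge\delta(x_j)/x_j^j$, the claim follows.
If the conclusion of (1) fails, then $\liminf\delta(x)/x^i=0$ for all $i\le j$.
Choosing $x_j,\dots,x_0$ in the same way then makes $\sum_{i\le j}\Delta_i(\delta;\bx)<c$.
\end{proof}

\begin{thm}\label{thm:order}
Let $A$ be a finite DG-ring with $\m^{\nu+1}=0$, and let $0<\tau\le1$.
There is an integer $0\le\theta\le\nu$ with the following property.
Suppose that $0\ncong M\in\D_{\ge0}(A)$, that $P_M$ converges on $(0,\tau)$, and that
\[
\sum_r(r+1)^\theta h_r(M)\tau^r<\infty.
\]
Then there is an integer $0\le p\le\theta$ such that
\[
P_M(t)\asymp(\tau-t)^{-p}\qquad\text{as }t\uparrow\tau .
\]
If $\tau=\rho$, then moreover $U(t)\asymp(\rho-t)^{-\theta}$ and $\theta\ge1$.
\end{thm}
\begin{proof}
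Since $U$ need not converge on $(0,\tau)$, we approximate $A$.
Let $\Lambda V\to A$ be a minimal model, and let $A^{(m)}=\Lambda(V_{\le m})$, a DG-subring of $\Lambda V$.
A superscript $(m)$ indicates an invariant computed over $A^{(m)}$. We write $t=\tau e^{-x}$.
By (\ref{eq:product}), $U^{(m)}$ converges on $(0,1)$.

Let $M\in\D_{\ge0}(A)$ be such that $H_M(\tau)<\infty$ and $P_M$ converges on $(0,\tau)$.
By (\ref{eq:filt}) we have $0\le\delta_M^{(m)}(x)\le H_M(\tau)$.
We claim that for each $x$,
\begin{equation}\label{eq:approx}
\delta_M^{(m)}(x)-P_M(t)\,\delta_A^{(m)}(x)\to0\qquad\text{as }m\to\infty .
\end{equation}
Put $\Gamma=\kk\otimes_{A^{(m)}}\Lambda V$, and let $F$ be the minimal resolution of $M$ over $\Lambda V$.
As $\Lambda V$ is semi-free over $A^{(m)}$, we have $P^{(m)}_A=H_\Gamma$ and $P^{(m)}_M=H_{\Gamma\otimes_{\Lambda V}F}$.
Since $\Gamma_i=0$ for $0<i\le m$, the DG-module $\Gamma\otimes_{\Lambda V}F_{<m}$ is a direct sum of shifts of $\Gamma$.
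The exact sequence $0\to F_{<m}\to F\to F_{\ge m}\to0$ and (\ref{eq:filt}) now give
\[
\bigl|P_M^{(m)}(t)-P_{F_{<m}}(t)H_\Gamma(t)\bigr|\le t^{-1}P_{F_{\ge m}}(t)H_\Gamma(t).
\]
Divide by $U^{(m)}(t)$. Since $P_{F_{\ge m}}(t)\to0$ and $\delta_A^{(m)}(x)$ is bounded, (\ref{eq:approx}) follows.

Let $\delta(x)$ be the limit of $\delta_A^{(m)}(x)$ along a fixed non-principal ultrafilter.
By (\ref{eq:approx}), the limit of $\delta_M^{(m)}(x)$ is $\widetilde\delta(x)=P_M(t)\delta(x)$.
The constants in Corollaries \ref{cor:upper} and \ref{cor:lower} do not depend on $m$.
So the inequality of Corollary \ref{cor:upper} holds for $\widetilde\delta$, and that of Corollary \ref{cor:lower} holds for $\delta$ with $j=\nu$.

By Lemma \ref{lem:calculus}(1), there is a least integer $\theta\ge0$ with $\liminf\delta(x)/x^\theta>0$, and $\theta\le\nu$.
Taking $M=A$ and applying Lemma \ref{lem:calculus}(2), we get $\delta(x)\asymp x^\theta$ as $x\downarrow0$.

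Now let $M$ be as in the statement. Since $M\ncong0$, the function $P_M(t)$ is bounded below by a positive constant.
Hence the least $j\ge0$ with $\liminf\widetilde\delta(x)/x^j>0$ satisfies $j\le\theta$.
For this $j$ the series in Corollary \ref{cor:upper} converges, so Lemma \ref{lem:calculus}(2) gives $\widetilde\delta(x)\asymp x^j$.
Therefore $P_M(t)\asymp x^{j-\theta}$. As $x\asymp\tau-t$, we may take $p=\theta-j$.

If $\tau=\rho$, we may take $M=\kk$. Then $\delta_\kk^{(m)}=1$, so $U(t)\delta(x)=1$ and $U(t)\asymp(\rho-t)^{-\theta}$.
Lemma \ref{lem:diverge} shows that $\theta\ge1$.
\end{proof}

\section{The growth of cotangent homology}\label{sec:cot}

In this section $A$ is a finite DG-ring whose cotangent complex $\LL=\LL_A$ is \textbf{not perfect}.
By (\ref{eq:product}), $U$ has infinitely many nonzero coefficients, so $0<\rho\le1$.
We let $\theta\ge1$ be the integer given by Theorem \ref{thm:order} for $\tau=\rho$.

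\begin{prop}\label{prop:log}
The series $P_\LL$ converges on $(0,\rho)$. As $t\uparrow\rho$, it tends to infinity and is $O\bigl(\log\frac1{\rho-t}\bigr)$.
In particular, there is no $p\in\ZZ$ with $P_\LL(t)\asymp(\rho-t)^{-p}$.
If $\rho<1$ then
\[
P_\LL(t)=\rho^\sigma\theta\,\log\frac1{\rho-t}+O(1).
\]
\end{prop}
\begin{proof}
Put $\varepsilon(t)=\sum_i\varepsilon_it^i=t^{-\sigma}P_\LL(t)$.
Theorem \ref{thm:order} gives $\log U(t)=\theta\log\frac1{\rho-t}+O(1)$.
Taking logarithms in (\ref{eq:product}) shows that $\varepsilon(t)\le2\log U(t)$, which proves convergence and the upper bound.
If $\rho=1$, then $\varepsilon(t)\to\dim_\kk V=\infty$.
If $\rho<1$, then $|\log(1+y)-y|\le Cy^2$ for $|y|\le\rho$, so that
\[
|\log U(t)-\varepsilon(t)|\le C\varepsilon(\rho^2)<\infty .
\]
As $t^\sigma=\rho^\sigma+O(\rho-t)$, this gives the remaining claims.
\end{proof}

\begin{thm}\label{thm:growth}
Let $N\ncong0$ be a DG-module with finite dimensional cohomology.
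Let $a_r$ denote either $h_r(\LL\lot_AN)$ or $h_{-r}(\RHom_A(\LL,N))$. Then
\[
\sum_{r\ge0}r^\theta a_r\rho^r=\infty\qquad\text{and}\qquad\limsup_{r\to\infty}a_r^{1/r}=\rho^{-1}.
\]
In particular, $a_r\neq0$ for infinitely many $r$.
\end{thm}
\begin{proof}
The DG-module $\RHom_A(\LL,N)$ is the $\kk$-dual of $\LL\lot_A\operatorname{Hom}_\kk(N,\kk)$, so it is enough to treat $M=\LL\lot_AN$.
After a shift, $N\in\D_{\ge0}(A)$.
The series $P_N$ converges on $(0,\rho)$ by (\ref{eq:filt}), and hence so does $P_M=P_\LL P_N$.
If the displayed sum were finite, Theorem \ref{thm:order} would apply to both $M$ and $N$.
Then $P_\LL=P_M/P_N\asymp(\rho-t)^{-p}$ with $p\in\ZZ$, contradicting Proposition \ref{prop:log}.
This proves the first claim and the inequality $\ge$ in the second.
The inequality $\le$ holds because $H_M(t)\le P_\LL(t)H_N(t)$, by (\ref{eq:filt}).
\end{proof}

This leaves open the possibility of very long gaps in the homology.
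We exclude it by applying Proposition \ref{prop:key} to truncations of $\LL$.

\begin{thm}\label{thm:window}
Suppose that $\rho<1$. There are $c,\lambda>0$ such that for every large $n$, some $i\in[n,\lambda n]$ satisfies
\[
h_i(\LL)\ge c\,i^{-\theta-1}\rho^{-i}.
\]
\end{thm}
\begin{proof}
Put $v_i=\rho^i\dim_\kk V_i$, $\kappa=\rho^\sigma\theta$, and $\phi(x)=\sum_iv_ie^{-ix}$.
By Proposition \ref{prop:log}, $\phi(x)=\kappa\log(1/x)+O(1)$ for $0<x\le1$.
Below, $q$ is a positive integer, and all constants are independent of $q$.

\emph{Step 1: the Poincar\'e series of a truncation.}
The difference $\phi(1/2q)-\phi(1/q)$ is bounded, and all its terms are non-negative. Hence
\begin{equation}\label{eq:dyadic}
\sum_{q\le i\le2q}v_i=O(1).
\end{equation}
Summing over dyadic intervals, we get $\sum_{i<q}iv_i=O(q)$ and $\sum_{i\ge q}v_ie^{-i/q}=O(1)$.
For $0<x\le1/q$ we have $0\le e^{-ix}-e^{-i/q}\le i/q$, and therefore
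\[
\sum_{i\ge q}v_ie^{-ix}=\phi(x)-\phi(1/q)+O(1)=\kappa\log\frac1{qx}+O(1).
\]
Let $M$ be the shift of $\LL_{\ge q}$ with $M_r=(\LL_{\ge q})_{q+r}$.
We use the notation of Section \ref{sec:splice} for this $M$, with $\tau=\rho$ and $j=\theta$.
We have
\[
\rho^qP_M(\rho e^{-x})=e^{qx}\sum_{i\ge q}v_ie^{-ix},\qquad U(\rho e^{-x})\asymp x^{-\theta}.
\]
So there is a constant $K_0\ge2$ such that
\begin{equation}\label{eq:deltaM}
\rho^q\delta_M(x)\asymp x^\theta\log\frac1{qx}\qquad\text{for }0<x\le\frac1{K_0q}.
\end{equation}

\emph{Step 2: the splices have large homology.}
For $K\ge2(\theta+1)K_0$, put
\[
\xi=\frac1{Kq},\qquad x_i=(i+2)\xi\quad(0\le i<\theta),\qquad x_\theta=\frac1{K_0q}.
\]
Then $x_\theta/2\le x_\theta-x_i\le x_\theta$ for $i<\theta$. By (\ref{eq:deltaM}),
\[
\rho^q\Delta_\theta(\delta_M;\bx)\asymp1,\qquad
\rho^q\Delta_i(\delta_M;\bx)=O\Bigl(\frac{\log K}{K}\Bigr)\quad(i<\theta),
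\]
with constants independent of $K$.
By Proposition \ref{prop:key}(2), we can fix $K$ so large that
\[
\rho^q\mu_\theta(-1;\bx)\ge c_1
\]
for some constant $c_1>0$.

\emph{Step 3: large $|\bn|$ contribute little.}
Let $\widetilde x_i=x_i-\xi$, so that $\widetilde t_i=e^\xi t_i$.
Since $\widetilde x_i\ge x_i/2$, we have $U(\widetilde t_i)/U(t_i)=O(1)$.
By (\ref{eq:deltaM}) and Proposition \ref{prop:key}(1), $\rho^q\mu_\theta(-1;\widetilde\bx)=O(1)$.
As $\bt^\bn=e^{-\xi|\bn|}\,\widetilde\bt^{\,\bn}$, the terms with $|\bn|>\lambda_0q$ contribute $O(e^{-\lambda_0/K})$ to $\rho^q\mu_\theta(-1;\bx)$.
Fix an integer $\lambda_0$ for which this contribution is at most $c_1/2$.
Then Proposition \ref{prop:key}(3) gives a constant $c_2>0$ with
\[
\sum_{0\le r\le\lambda_0q+\theta}(r+1)^\theta\,h_{q+r}(\LL_{\ge q})\,\rho^{q+r}\ge c_2 .
\]

\emph{Step 4: removing the truncation.}
By Lemma \ref{lem:trunc}, the last inequality implies
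\[
c_2\le Cq^\theta\sum_{i=q}^{(\lambda_0+1)q+\theta}h_i(\LL)\rho^i+C(v_{q-D-1}+\dots+v_{q-1}).
\]
Let $n$ be large. By (\ref{eq:dyadic}) and averaging, there is $q\in[n,2n]$ for which the last term is $O(1/n)$, hence at most $c_2/2$.
With $\lambda=2\lambda_0+3$ we obtain
\[
\sum_{n\le i\le\lambda n}h_i(\LL)\rho^i\ge c_3n^{-\theta}
\]
for some $c_3>0$. The largest term of this sum satisfies the required inequality.
\end{proof}

\begin{exa}
The exponent $-\theta-1$ cannot be improved in general.
Let $\sigma=+1$ and let $A=\QQ\oplus\QQ^r[-3]$ be the cohomology of a wedge of $r\ge2$ three-spheres.
Then $U(t)=1/(1-rt^2)$, so $\theta=1$.
The space $V_{2m+1}$ is dual to the weight $m$ part of a free Lie algebra on $r$ generators, of dimension $l_m=r^m/m+O(r^{m/2})$.
The differential of $\LL$ is dual to the bracket with the generators, which is surjective in weights $m\ge2$.
So the homology of $\LL$ in degrees $>3$ is concentrated in even degrees, with $h_{2m+2}(\LL)=rl_{m-1}-l_m\sim r^m/m^2$.
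\end{exa}

\section{Non-positive DG-rings and Herzog's conjecture}\label{sec:alg}

Here $\sigma=-1$. We begin with the reduction to finite DG-rings.

Let $Q$ be a noetherian local $\QQ$-algebra with residue field $\kk$.
Let $A$ be a non-positive noetherian local DG-ring over $Q$, such that $Q\to\HH^0(A)$ is surjective and $A$ is perfect as a complex of $Q$-modules.
Choose a quasi-isomorphism $S\to A$, where $S$ is obtained from $Q$ by freely adjoining finitely many variables in each negative degree.
Then $\LL_{A/Q}=A\otimes_S\Omega^1_{S/Q}$.
For rings this is the usual cotangent complex, because $\QQ\subseteq Q$; see \cite[Section 9]{Qu}.

The derived fiber $B=\kk\otimes_QS$ is connected and has finite dimensional cohomology.
By Section \ref{sec:models}, the results above apply to it.
For a DG-module $N$ over $A$, let $\bar N=B\lot_SN$. As a complex, this is $\kk\lot_QN$.
By base change,
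\begin{equation}\label{eq:fiber}
\overline{\LL_{A/Q}\lot_AN}\cong\LL_B\lot_B\bar N,\qquad\kk\lot_B\bar N\cong\kk\lot_AN .
\end{equation}
In particular $\kk\lot_B\LL_B\cong\kk\lot_A\LL_{A/Q}$, so $\LL_B$ is perfect if and only if $\LL_{A/Q}$ is perfect.
If $Q$ is regular, then $\kk$ is perfect over $Q$, and we also have an isomorphism of complexes
\begin{equation}\label{eq:fiberhom}
\kk\lot_Q\RHom_A(\LL_{A/Q},N)\cong\RHom_B(\LL_B,\bar N).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:dg}]
Clearly (1) implies (2) and (3). Suppose that $\LL_{A/Q}$ is not perfect.
Since $Q$ is regular, $\bar N$ has finite dimensional cohomology, and $\bar N\ncong0$ by Nakayama's lemma.
By Theorem \ref{thm:growth}, both $\LL_B\lot_B\bar N$ and $\RHom_B(\LL_B,\bar N)$ have infinite amplitude.
The functor $\kk\lot_Q-$ preserves finite amplitude, so by (\ref{eq:fiber}) and (\ref{eq:fiberhom}), conditions (2) and (3) both fail.
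\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:herzog}]
Take $A=R$, and let $U$ and $\rho$ be the invariants of $B$.
As $I\subseteq\mathfrak n^2$, the Poincar\'e series of $\kk$ over $R$ equals $(1+t)^{\dim Q}U(t)$; see \cite[Sections 7.1 and 7.2]{Av}.
Thus $\rho=\rho_R$. By Classical Theorem \ref{cA}, $\rho<1$ and $\LL_B$ is not perfect.
The hyper-Tor spectral sequence over $Q$, together with (\ref{eq:fiber}) and (\ref{eq:fiberhom}), gives
\begin{align*}
h_r(\LL_B\lot_B\bar N)&\le\sum_{p=0}^{\dim Q}\beta(\AQ_{r-p}(R/Q;N)),\\
h_{-r}(\RHom_B(\LL_B,\bar N))&\le\sum_{p=0}^{\dim Q}\beta(\AQ^{r+p}(R/Q;N)).
\end{align*}
Now (1) follows from Theorem \ref{thm:growth}.
For (2), take $N=R$, apply Theorem \ref{thm:window} with $2n$ in place of $n$, and adjust $c$ and $\lambda$.
\end{proof}

Over a singular base, $\kk\lot_Q-$ does not preserve finite amplitude.
This is where we need Theorem \ref{thm:order} for values of $\tau$ other than $\rho$.

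\begin{proof}[Proof of Theorem \ref{thm:relative}]
Factor the map through a localization of a polynomial ring over $Q$, and localize at a prime of $R$.
This preserves finite flat dimension, and changes the cotangent complex only by a finite free module.
So we may assume that $Q\to R$ is a surjection of local rings.
By \cite{AH}, a surjection of finite flat dimension between noetherian local $\QQ$-algebras is a complete intersection map if its cotangent complex is perfect.
Suppose that $\LL_{R/Q}$ is not perfect, and put
\[
P(t)=\sum_i\dim_\kk\AQ_i(R/Q;\kk)\,t^i .
\]
This is $P_{\LL_B}$, where $B$ is the derived fiber of $Q\to R$.
By Proposition \ref{prop:log} there is $0<\tau\le1$ such that $P$ converges on $(0,\tau)$, and $P(t)\asymp(\tau-t)^{-p}$ holds for no integer $p$.

Now write the completion $\widehat R$ as a quotient of a regular local $\QQ$-algebra $Q'$, and let $B'$ be the derived fiber of $Q'\to\widehat R$.
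Consider the DG-module
\[
M=\kk\lot_{Q'}\bigl(\widehat R\otimes_R\LL_{R/Q}\bigr)
\]
over $B'$. It has finite dimensional cohomology, because $\amp(\LL_{R/Q})<\infty$ and $Q'$ is regular.
By the second isomorphism in (\ref{eq:fiber}), $P_M=P$.
This contradicts Theorem \ref{thm:order} for $B'$ and $\tau$.
\end{proof}

\begin{rem}
We use characteristic zero to identify the Betti numbers of the cotangent complex with the exponents in (\ref{eq:product}).
This identification fails in positive residue characteristic, and we do not prove Herzog's conjecture there.
For recent work on cotangent complexes of finite flat dimension in positive characteristic, see \cite{Sc}.
\end{rem}

\section{Non-negative DG-rings and free loop spaces}\label{sec:top}

Here $\sigma=+1$ and $\kk=\QQ$.
Let $X$ be a rationally hyperbolic space with Sullivan minimal model $\Lambda V$, and let $A$ be a finite quasi-isomorphic quotient of $\Lambda V$.
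Then $V$ is dual to $\pi_*(X)\otimes\QQ$, and $U(t)=\sum_ib_i(\Omega X)t^i$.
So $\LL_A$ is not perfect, and $\rho=\rho_X<1$.

\begin{proof}[Proof of Theorem \ref{thm:loop}]
By \cite{VS}, the rational cohomology of $\mathcal LX$ is that of $\Lambda V\otimes\Lambda(sV)$, where $sV=V[1]$.
The differential extends that of $\Lambda V$ by $d(sv)=-s(dv)$, where $s$ is the derivation with $v\mapsto sv$ and $sv\mapsto0$.
It preserves the word length in $sV$, and the summand of word length one is $\Omega^1_{\Lambda V/\QQ}[1]$. Therefore
\[
b_i(\mathcal LX)\ge h_{i+1}(\LL_A).
\]
The first claim follows from Theorem \ref{thm:window}, after adjusting $c$ and $\lambda$.
Applying it with $\lfloor n/\lambda\rfloor$ in place of $n$ shows that for $1<\gamma<\rho^{-1/\lambda}$,
\begin{equation}\label{eq:max}
\max_{i\le n}b_i(\mathcal LX)\ge\gamma^n\qquad\text{for all large }n .
\end{equation}
It also shows that $\limsup b_n(\mathcal LX)^{1/n}\ge\rho^{-1}$.
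The Serre spectral sequence of $\Omega X\to\mathcal LX\to X$ gives $\sum_ib_i(\mathcal LX)t^i\le H_A(t)U(t)$, and hence the opposite inequality.
\end{proof}

A Riemannian metric is called bumpy if all its closed geodesics are non-degenerate. This is a generic condition.

\begin{cor}\label{cor:geo}
Let $X$ be a closed simply connected rationally hyperbolic manifold with a bumpy metric.
Let $\mathcal N(\ell)$ be the number of geometrically distinct closed geodesics of length at most $\ell$.
There is $\gamma>1$ such that $\mathcal N(\ell)\ge\gamma^\ell$ for all large $\ell$.
\end{cor}
\begin{proof}
By Gromov \cite{Gr}, as sharpened by Ballmann and Ziller \cite{BZ}, for a bumpy metric on a closed simply connected manifold there are $\alpha,\alpha'>0$ such that
$\mathcal N(\ell)\ge\alpha\max_{i\le\alpha'\ell}b_i(\mathcal LX)$ for all large $\ell$.
Now use (\ref{eq:max}).
\end{proof}

\begin{cor}\label{cor:map}
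Let $f:Z\to X$ be a map between simply connected finite CW complexes, with $X$ rationally hyperbolic. Then
\[
\limsup_{n\to\infty}\bigl(\dim_\QQ\pi_n(\operatorname{Map}(Z,X),f)\otimes\QQ\bigr)^{1/n}=\rho_X^{-1}>1 .
\]
In particular, the space of self-equivalences of $X$ has infinitely many nonzero rational homotopy groups.
\end{cor}
\begin{proof}
Let $N$ be the minimal model of $Z$, viewed as a DG-module over $\Lambda V$ through a model of $f$.
By \cite[Theorem 2.1]{LS}, for $n\ge2$ the group in question is the cohomology in degree $-n$ of
\[
\operatorname{Der}(\Lambda V,N)=\RHom_{\Lambda V}(\Omega^1_{\Lambda V/\QQ},N).
\]
Apply Theorem \ref{thm:growth}. For the last claim, take $f$ to be the identity.
\end{proof}

\begin{rem}
The constant $\lambda$ produced by our proof is large.
We do not know whether it can be taken arbitrarily close to $1$.
That would give the finer \emph{controlled} exponential growth studied in \cite{FHT13,HT}.
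\end{rem}

\end{document}
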